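# The self-avoiding molecular switch: tight loops, entropy activation, and the number of chain configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scaling arguments predict that a polymer closed into a loop by a slip-link turns from a linear chain into a ring when sliding rings on the loop are set free. We prove such a transition for a fully self-avoiding lattice chain in three dimensions, without any scaling hypothesis. While the rings are bound to the slip-link, the typical loop stays finite however long the chain is. When enough of them are released, the loop takes up almost the whole chain. Merely immobilising the rings on the chain does not reverse this. The proof combines an entropy inequality for long-range contacts with a new bound, $\mu^N\exp(CN^{1/3}\log^3N)$, on the number of $N$-step self-avoiding walks, which lowers the exponent $2/5$ obtained by Kesten in 1964.

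---

The parts of a catenane or a rotaxane can move relative to one another without breaking a bond [1]. The entropy of this motion can be put to work. Hanke and Metzler [2] proposed a molecule in which a slip-link separates a loop of variable length $\ell$ from a chain of length $L$, and $n$ small rings slide on the loop. From the scaling theory of polymer networks [3,4] they obtained the loop distribution $\ell^{\,n-\theta}$, with $\theta\approx2.24$ in three dimensions. The bare loop should therefore be tight, and mobile rings should convert the molecule into a ring polymer.

Competition between slip-links, rings and knots has since been simulated [5,6], and the pressure of sliding rings has been used in models of molecular pistons and tendons [7,8]. The exponent $\theta$ also governs the contacts between the two halves of a chain [9]. For self-avoiding chains in three dimensions, however, these predictions rest on assumed scaling forms or on numerical estimates. The rigorous results known to us give exponential growth rates for such shapes, and counts when one part has a fixed size [10]. They do not decide how the length is shared between the loop and the tails.

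Here we prove that both states of the switch exist, and we correct the mechanism that selects between them.

Let the chain be a self-avoiding walk $\omega_0=0,\omega_1,\dots,\omega_L$ on $\mathbb Z^d$, $d\ge2$, whose bond $i$ joins $\omega_{i-1}$ to $\omega_i$. We take $L$ large and odd, so that the chain can close. A *contact* is a pair of bonds $i<j$ that form opposite sides of a unit square. The slip-link encircles one contact. The loop then has the $\ell=j-i$ monomers $\omega_i,\dots,\omega_{j-1}$, and the two tails together have $s=L-1-\ell$ bonds. Let $Z(\ell)$ be the number of walks with one marked contact of loop length $\ell$.

As in Ref. [2], the rings are thin and independent. Each either occupies a monomer of the loop or is bound to the slip-link, with binding energy $E$ and Boltzmann weight $w=e^{E/k_BT}$. Thus
$$P(\ell)\propto(w+\ell)^n\,Z(\ell).\tag{1}$$
The activated state of Ref. [2] corresponds to $w=0$. We write $P_0$ for the law without rings.

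Let $c_m$ count the $m$-step self-avoiding walks from the origin, let $p_m$ count the $m$-step polygons up to translation, and put $\mu=\lim c_m^{1/m}$. Define $\Delta(N)$ as the smallest number $\Delta\ge1$ such that
$$c_m\le e^{\Delta}\mu^m\quad(m\le N),\qquad p_m\ge e^{-\Delta}\mu^m\quad(4\le m\le N+1,\ m\text{ even}).\tag{2}$$
Throughout, $C$ is a positive constant that depends only on $d$ and may change from line to line.

We prove four statements. First, if $n=0$ or $w\ge nL$, then
$$P(\ell\ge k)\le C\,\frac{\Delta(k)}{k}\quad(k\ge1),\qquad\langle\ell\rangle\le C\,\Delta(L).\tag{3}$$
Second, for all $n$ and $w$, the tails obey
$$P(\ell=L-1-s)\le C(s+1)\,e^{-\lambda s+3\Delta(s)},\qquad\lambda=\frac{n}{w+L}.\tag{4}$$
Third,
$$\Delta(N)\le C\,N^{1/d}\log^3N\qquad(N\ge2).\tag{5}$$
Fourth, for $w=0$, any $0<\epsilon<1$ and any fixed $n>C/\epsilon$,
$$P\big(\ell\ge L^{1-1/d-\epsilon}\big)\to1\tag{6}$$
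along an infinite sequence of chain lengths.

The bound (5) is of interest in its own right. Hammersley and Welsh [11] showed that $\log(c_N/\mu^N)\le CN^{1/2}$, and Kesten [12] obtained $CN^{2/(d+2)}\log N$. To our knowledge the latter has remained the best bound in $d=3$ and $d=4$. Equation (5) lowers its exponent from $2/5$ to $1/3$ and from $1/3$ to $1/4$, respectively.

In three dimensions, Eqs. (3)–(5) describe a complete switch. With bound rings,
$$P(\ell\ge k)\le C\,k^{-2/3}\log^3k\qquad(k\ge2)\tag{7}$$
uniformly in $L$. The loop is therefore *tight*, and its distribution decays faster than the $k^{-1/2}$ of an ideal chain. If instead $\lambda\gg L^{-2/3}\log^3L$, then $\ell/L\to1$ in probability, because (4) gives $P(s\ge\epsilon L)\le CL^2e^{-\epsilon\lambda L+3\Delta(L)}$. If $\lambda$ stays bounded away from zero, even $\langle s\rangle$ is bounded, and the molecule is a ring polymer with two microscopic tails.

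For example, take $n\ge L^{1/3+\epsilon}$ and $k_BT_0=E/\log(nL)$. For $T\le T_0$ we have $w\ge nL$, and the molecule is a linear chain. For $T\ge\frac43T_0$ we have $w\le(nL)^{3/4}$, hence $\lambda\ge\frac12L^{-2/3+\epsilon/4}$, and it is a ring.

The derivations use the following standard facts [13,14]. The *height* of a site is its first coordinate. A *bridge* is a self-avoiding walk whose heights satisfy $h_0<h_t\le h_m$ for $1\le t\le m$, and $b_m$ counts the $m$-step bridges.

(a) One has $b_m\le\mu^m\le c_m$, $\;b_mb_{m'}\le b_{m+m'}$, and $\sum_mb_m\mu^{-m}=\infty$.

(b) For even lengths of at least four, $p_mp_{m'}\le(d-1)p_{m+m'}$, $\;p_m\le p_{m+2}$, and $p_m^{1/m}\to\mu$. For all $m\ge1$, $\;p_{2m+2}\ge(2m)^{-C}b_m^2$.

(c) Call three consecutive sides of a unit square a U-turn. By Kesten's pattern theorem there is $\delta>0$ such that, for large $m$, at most $(\mu-\delta)^m$ of the $m$-step walks have fewer than $\delta m$ U-turns.

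Every U-turn provides a contact, and every bond lies in $\kappa=2(d-1)$ squares. Hence (c) gives
$$Lc_L/C\le\sum_\ell Z(\ell)\le CLc_L.\tag{8}$$

We begin with the tight state, Eq. (3). The idea is that each contact between two parts of the chain would offer an extra configuration if these parts were allowed to overlap. Many contacts would then make the separated parts more numerous than (2) permits. Recognising a modification by the intersection it creates is a device also used in Ref. [15].

Divide the bonds into $M$ consecutive blocks of lengths $1\le k_1,\dots,k_M\le k$. Let $X(\omega)$ count the contacts whose bonds lie in different blocks. Discard those whose earlier bond is the last bond of a block; there are at most $\kappa M$ of them. For every remaining contact $(i,j)$, neither end of bond $i$ belongs to the block containing bond $j$. A contact shares a monomer with at most $6\kappa$ contacts, itself included. A fixed greedy rule therefore selects
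$$Y(\omega)\ge\frac{X(\omega)-\kappa M}{6\kappa}$$
of the remaining contacts with no monomer in common.

Choose any subset of the selected contacts. For each $(i,j)$ in it, replace bond $j$ by the other three sides of the square, so that the path makes a detour through both ends of bond $i$. Each block remains self-avoiding, since its new sites are distinct and did not belong to it before. The inserted visits are exactly the second visits of the whole path to a site. Deleting them recovers both $\omega$ and the subset, so the construction is injective.

Give each detour the weight $y=\frac12(2d-1)^{-2}$. Since $c_{k_a+2m}\le(2d-1)^{2m}c_{k_a}$,
$$\sum_\omega(1+y)^{Y(\omega)}\le\prod_{a=1}^M\sum_{m\ge0}y^mc_{k_a+2m}\le\prod_{a=1}^M2c_{k_a}\le\big(2e^{\Delta(k)}\big)^Mc_L.\tag{9}$$
Jensen's inequality now yields the contact inequality
$$\sum_\omega X(\omega)\le C\,M\,\Delta(k)\,c_L.\tag{10}$$

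For $k\le L$, use $M=\lceil L/k\rceil\le2L/k$ blocks. Every contact with $\ell\ge k$ joins different blocks, so (8) and (10) give $P_0(\ell\ge k)\le C\Delta(k)/k$. Next use two blocks, cut at monomer $x$, and sum (10) over $x=1,\dots,L-1$. A contact of loop length $\ell$ is counted exactly $\ell$ times, so $\sum_\ell\ell Z(\ell)\le CL\Delta(L)c_L$. This proves (3) for $n=0$. For $w\ge nL$ we have $1\le(1+\ell/w)^n\le e$, hence $P\le eP_0$, and (3) follows again.

In Ref. [2] the tight state is produced differently: a ring is trapped on a monomer, and the loop is assigned the law $P_0$. But both strands still slide through the slip-link, so the loop can move past the trapped ring. Let $Z_{\mathbf x}(\ell)$ count the configurations whose loop contains the prescribed monomers $\mathbf x=(x_1,\dots,x_n)$. Then, exactly,
$$\sum_{\mathbf x}Z_{\mathbf x}(\ell)=\ell^nZ(\ell).\tag{11}$$
The law with trapped rings is thus the activated law conditioned on $\mathbf x$. Trapping the rings of an equilibrated ensemble leaves its loop distribution unchanged.

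Trapping a single ring on a uniformly chosen monomer does not remove the factor $\ell$ either. By (10), $\sum_\ell Z_x(\ell)\le C\Delta(L)c_L$ for each $x$. By (8) and (11), the resulting distribution is therefore at least $\ell P_0(\ell)/[C\Delta(L)]$. This is why the rings in (1) bind to the slip-link itself.

We turn to the activated state, Eq. (4). By (b) and (c), at least half of the polygons of length $L+1$ have $\delta L$ or more U-turns. Removing the middle bond of a U-turn leaves an $L$-step walk whose first and last bonds are in contact. Distinct choices give distinct walks, so
$$Z(L-1)\ge L\,p_{L+1}/C.\tag{12}$$

For an upper bound on $Z(\ell)$, consider the bonds $i,\dots,j$ of a marked walk. If bonds $i$ and $j$ are antiparallel, then $\omega_{i-1},\dots,\omega_j$ closes into a polygon of length $m=\ell+2$. If they are parallel, then $\omega_{i-1},\dots,\omega_{j-1}$ closes into a polygon of length $m=\ell+1$, and step $j$ repeats step $i$. Parity decides which case occurs, so there are at most $2mp_m$ possible middle parts. The tails can be chosen in at most $(s+1)\mu^se^{2\Delta(s)}$ ways.

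The number $m'=L+1-m$ equals $s$ or $s+1$. For $m'\ge4$, fact (b) gives
$$p_m\le(d-1)\,p_{L+1}/p_{m'}\le C\,p_{L+1}\,\mu^{-s}e^{\Delta(s)}.$$
For $m'\le2$ the final bound follows from monotonicity. Together with (12),
$$Z(L-1-s)\le C(s+1)\,e^{3\Delta(s)}\,Z(L-1).\tag{13}$$
The ratio of the corresponding ring weights in (1) is $[1-s/(w+L-1)]^n\le e^{-\lambda s}$. This proves (4).

Both states are now controlled by $\Delta$, and we must prove (5). The plan is to lead the end of a walk out of the walk at small cost. Partial unfolding, combined with a short bridge translated so as to meet the rest of the walk rarely, goes back to Kesten [12] (see Sec. 3.3 of Ref. [13]). The new ingredient is a connecting path that is random on every length scale. It is built from stretched strings of blobs, as in the picture of Pincus [16]. We obtain these by unfolding interior turns, an operation related to that of Ref. [17].

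Call a self-avoiding walk a *branch* if it attains its minimal and maximal heights at its two ends, ties allowed. Its *span* is the difference of these heights, and it is *rising* if it starts at the minimum. A bridge is the step $e_1$ followed by a rising branch. A *half-space walk* is a self-avoiding walk that starts at its minimal height. Following Ref. [11], cut such a walk at its last maximum, then at the last minimum of the remainder, and so on. This gives branches of alternating direction, whose spans satisfy
$$h_1\ge h_2>h_3>\cdots\ge0.\tag{14}$$
The same notions apply to any other coordinate.

The first step is to construct the connecting pieces. We claim that for integers $J\ge2$ and $1\le r\le J^2$ there is a set $\mathcal H_r$ of bridges from $0$ to $(r,\dots,r)$, all of the same length $m_r$, with
$$m_r\le C\Big(J+\frac{r^d}{J^{d-1}}\Big),\qquad|\mathcal H_r|\ge\mu^{m_r}e^{-CJ\log^2J}.\tag{15}$$

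Fix an integer $D$ with $1\le D\le J$. Put $\tau_0=0$, and let $\tau_a$ be the first time after $\tau_{a-1}$ at which the walk is at sup-distance $D$ from $\omega_{\tau_{a-1}}$. Let $\mathcal S$ be the set of self-avoiding walks that end at time $\tau_J$. Their lengths $|\omega|$ are at most $J(2D)^d$, and
$$\sum_{\omega\in\mathcal S}\mu^{-|\omega|}\ge1.\tag{16}$$
Indeed, every self-avoiding walk is a string of members of $\mathcal S$ followed by a piece of bounded length. If (16) failed, $\sum_mc_m\mu^{-m}$ would converge, contrary to (a).

Let $x(t)$ be one coordinate of a walk in $\mathcal S$. Comparing each time with the latest $\tau_a$ not exceeding it shows that, for any $t_0<\dots<t_q$,
$$\sum_{a=1}^q|x(t_a)-x(t_{a-1})|\le D(J+2q).\tag{17}$$
If $x$ is constant, the walk is a single branch in this coordinate. Otherwise maximise the left side of (17) subject to $q\le J$, and take a maximiser with the smallest $q$. Its increments are nonzero and alternate in sign, since otherwise a time could be dropped. Each peak $t_a$ maximises $x$ on $[t_{a-1},t_{a+1}]$, since otherwise moving it would increase the sum. Here $t_{-1}$ and $t_{q+1}$ denote the two ends of the walk. Each valley likewise minimises $x$.

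The $q$ inner pieces are therefore branches. The two outer pieces, read outwards, are half-space walks up to reflection. If one of them has $g$ branches, then (14) and (17) give $g(g-1)/2\le D(J+2g)$, so $g\le CJ$. We have thus cut the walk into at most $CJ$ branches. The sum of their spans is at most $CJD$ by (17), and at least $\sum_a|x(\tau_a)-x(\tau_{a-1})|$ by maximality.

Reflect the falling branches in this coordinate, and insert one positive step between consecutive branches. The branches now occupy disjoint slabs, so the new walk is self-avoiding. The other coordinates only acquire pauses, and their cuts remain valid. Treat all $d$ coordinates in turn. The result is a *box walk*: it ends at a point $(u_1,\dots,u_d)$ and stays in $\prod_a[0,u_a]$. Its length is at most $CJD^d$, and
$$JD\le u\equiv u_1+\dots+u_d\le KJD$$
for a constant $K=K(d)\ge1$.

The positions of the inserted steps and the list of reflections determine the original walk, so the map is at most $J^{CJ}$-to-one. By (16), for some endpoint and some length, the images have total weight $\sum\mu^{-|\omega|}\ge J^{-CJ}$. A concatenation of box walks is a self-avoiding box walk, because successive boxes meet only at a corner. Concatenate $d$ of our walks, with their coordinates cyclically shifted by $0,\dots,d-1$. This gives box walks ending at $(u,\dots,u)$, of a common length at most $CJD^d$ and of total weight at least $J^{-CJ}$.

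To reach $(r,\dots,r)$ exactly, begin with the steps $e_1,\dots,e_d$. While the remaining distance $r'$ in each coordinate is at least $KJ$, append one of these walks with $D=\lfloor r'/(KJ)\rfloor$. Since $r'/(2K)\le u\le r'$, the remaining distance falls geometrically, and there are at most $C\log J$ rounds. Finish with a fixed staircase of fewer than $dKJ$ steps. Adding the lengths and multiplying the weights proves (15).

The second step is to bound the cost of a few self-intersections. Let $N$ be large, and put
$$J=\lceil N^{1/d}\rceil,\qquad z=\min_{1\le m\le2N}b_m^{-1/m}\ge1/\mu.\tag{18}$$
From now on a path of length $m$ has weight $z^m$. Working with $z$ in place of $1/\mu$ will also give the lower bound on polygons; Ref. [18] uses a similar truncation. Rising branches of length below $2N$, including the empty one, have total weight $B\le2\mu N$.

Consider lattice paths of length below $2N$ that start at their minimal height, end at their maximal height, and step onto a previously visited site at most $I$ times. Erasing loops in chronological order leaves a rising branch and at most $I$ simple closed loops, possibly of length two. Each loop is specified by a rising branch, a falling branch, a root and a place of insertion. The total weight of these paths is therefore at most
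$$B\sum_{i\le I}(4N^2B^2)^i\le N^{C(I+1)}.\tag{19}$$

The third step is to bound the total weight $H$ of half-space walks of length at most $N$. Those with at most $J$ branches contribute at most $B^J$. Any other consists of $J$ branches and a remainder $\eta$. Reflect these pieces so that each starts at its minimal height. One of the $J$ branches, $\beta$, has length at most $N/J$. By (14), its span is at least the height range of $\eta$. Hence
$$H\le B^J+JB^{J-1}G,\tag{20}$$
where $G$ is the total weight of all pairs $(\eta,\beta)$ with these properties and with $|\eta|+|\beta|\le N$.

Fix such a pair. Starting at the end of $\eta$, grow a random connector $\gamma$ in stages $j=0,\dots,j_*-1$, where $j_*$ is the least integer with $2^{j_*d}\ge J^{2d-2}$. Put $v_1=(1,\dots,1)$ and $v_a=v_1-2e_a$ for $2\le a\le d$. In stage $j$, toss a fair coin for each $a=1,\dots,d$. On heads, append an independent uniform member of $\mathcal H_{2^j}$, reflected so that its displacement is $2^jv_a$. After the last stage, append the step $e_1$ and then $\beta$.

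Everything appended to $\eta$ is a concatenation of bridges, and so avoids itself. The whole path starts at its minimal height. It ends at its maximal height, because the span of $\beta$ is at least the range of $\eta$. By (15), its length is at most $N+C(J\log J+J^{d-1})<2N$. Its only repeated visits are the returns of the appended part to $\eta$.

These returns are rare. The $v_a$ are linearly independent, so the starting point of stage $j$ is uniformly distributed over $2^{jd}$ sites. It is also independent of all later steps. Since $\eta$ has at most $N+1$ sites, the expected number of returns during stage $j$ is at most
$$d\,m_{2^j}\min\{1,(N+1)2^{-jd}\}\le C\Big(J+\frac{N+1}{J^{d-1}}\Big)\le CJ.\tag{21}$$
For the final step and $\beta$, it is at most $(N/J+1)(N+1)/J^{2d-2}\le4J$. There are at most $C\log J$ stages. By Markov's inequality, with probability at least $1/2$ there are at most $I=CJ\log J$ returns in all. Call such connectors good.

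The endpoint of $\gamma$ determines the coin tosses, and the lengths $m_{2^j}$ then determine its pieces. By (15), each $\gamma$ therefore has probability at most $\mu^{-|\gamma|}e^{CJ\log^3J}\le z^{|\gamma|}e^{CJ\log^3J}$. For every pair $(\eta,\beta)$, the good connectors thus have total weight at least $\frac12e^{-CJ\log^3J}$. The whole path and two cutting times determine $(\eta,\gamma,\beta)$. Summing over pairs and using (19), we find
$$\tfrac12\,z\,G\,e^{-CJ\log^3J}\le(2N)^2N^{C(I+1)}.$$
Hence $G$, and by (20) also $H$, is at most $e^{CJ\log^3J}$. Any self-avoiding walk splits at a lowest site into two half-space walks, so
$$c_Nz^N\le H^2\le e^{F(N)},\qquad F(N)=CN^{1/d}\log^3N.\tag{22}$$
Since $z\ge1/\mu$, this is the bound on walks required for (5).

For polygons, insert $c_N\ge\mu^N$ into (22). By (18), some $m\le2N$ then satisfies $b_m\ge\mu^me^{-mF(N)/N}$. Given a large length $t$, take $N=\lfloor t/2\rfloor$ and write $t=qm+t'$ with $0\le t'<m$. Then $q\ge1$ and $t'<t/2$. From $b_t\ge b_m^qb_{t'}$ we obtain
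$$\log(\mu^t/b_t)\le3F(t)+\log(\mu^{t'}/b_{t'}).$$
Iteration gives $\log(\mu^t/b_t)\le CF(t)$, and the last inequality in (b) transfers this to polygons. This completes the proof of (5).

It remains to show that a fixed number of rings already swells the loop, Eq. (6). We first note that, for even $k$ with $4\le k<L$,
$$Z(k)\ge c_{L-k}\,p_k/C.\tag{23}$$
In each of the $2d$ lattice directions, the outermost plane met by a walk contains one of its bonds, unless that plane is met only at endpoints whose bonds are perpendicular to it. This exception occurs in at most two directions, and never for a polygon. We can therefore orient a given polygon and place it beyond an outermost plane of a given walk, so that two bonds face each other across a square. Replacing them by the other two sides of the square gives a walk with a marked contact of loop length $k$. The construction is at most $2^dd!$-to-one, which proves (23).

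By (a), $b_m\ge m^{-2}\mu^m$ for infinitely many $m$. By (b), $p_k\ge k^{-C}\mu^k$ for infinitely many even $k$. Take a large such $k$, and put $q=\lceil k^{1/(d-1)}\log^7k\rceil$. Equation (5) gives $\Delta(2qk+1)\le q$. The numbers $\log(c_m/\mu^m)$ at $m=qk+1,(q+1)k+1,\dots,2qk+1$ thus lie in $[0,q]$, and one of their $q$ successive increments is at most one. This yields an odd $L=k^{d/(d-1)+o(1)}$ with $c_{L-k}\mu^k\ge c_L/e$.

For this $L$, Eqs. (8) and (23) give $P_0(k)\ge k^{-C}$. With $w=0$ it follows that
$$P(\ell\le k^{1-\epsilon})\le\frac{k^{(1-\epsilon)n}}{k^nP_0(k)}\le k^{C-\epsilon n}.\tag{24}$$
Since $k^{1-\epsilon}\ge L^{1-1/d-\epsilon}$ for large $k$, this proves (6).

The transition from linear chain to ring polymer is thus a property of the self-avoiding model itself. We have not proved the value $\theta\approx2.24$, nor that $\langle\ell\rangle$ is bounded in three dimensions, nor that two rings make the loop macroscopic. If $P_0(\ell)=\ell^{-\theta+o(1)}$ for long chains, our unconditional three-dimensional result is $\theta\ge5/3$.

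Equations (3) and (4) do, however, turn any better count of configurations into a sharper switch. Suppose only that $c_m/\mu^m$ and $\mu^m/p_m$ are bounded by powers of $m$, which is much less than network scaling assumes. Then $\theta\ge2$, the bare loop has $\langle\ell\rangle\le C\log L$, and $n\gg\log L$ free rings give $\ell/L\to1$. On the square lattice, a recent preprint of Lu [18] gives $\Delta(N)\le\exp(C\sqrt{\log N})$ by a planar argument. With it, our inequalities give $\theta\ge2$ there, and $L^{o(1)}$ rings suffice for the transition. For $d\ge5$ one has $c_m\le C\mu^m$ [19]. Since the proof of (3) uses only the first inequality in (2), the mean size of the bare loop is then bounded.

The estimates (10) and (13) concern the chain alone. They can therefore be combined with other ring weights, such as those of bulky or mutually attracting rings.

---

[1] *Molecular Catenanes, Rotaxanes and Knots*, edited by J.-P. Sauvage and C. Dietrich-Buchecker (Wiley-VCH, Weinheim, 1999).

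[2] A. Hanke and R. Metzler, Chem. Phys. Lett. **359**, 22 (2002); arXiv:cond-mat/0203539.

[3] B. Duplantier, Phys. Rev. Lett. **57**, 941 (1986).

[4] R. Metzler, A. Hanke, P. G. Dommersnes, Y. Kantor, and M. Kardar, Phys. Rev. E **65**, 061103 (2002).

[5] R. Zandi, Y. Kantor, and M. Kardar, arXiv:cond-mat/0306587.

[6] A. Bonato, D. Marenduzzo, and D. Michieletto, arXiv:2010.16205.

[7] E. M. Sevick and D. R. M. Williams, Langmuir **26**, 5864 (2010).

[8] T. Müller, J.-U. Sommer, and M. Lang, Soft Matter **15**, 3671 (2019).

[9] M. Baiesi, E. Orlandini, and A. L. Stella, Phys. Rev. Lett. **87**, 070602 (2001).

[10] S. G. Whittington, *Lattice tadpoles*, arXiv:2605.05137.

[11] J. M. Hammersley and D. J. A. Welsh, Quart. J. Math. Oxford (2) **13**, 108 (1962).

[12] H. Kesten, J. Math. Phys. **5**, 1128 (1964).

[13] N. Madras and G. Slade, *The Self-Avoiding Walk* (Birkhäuser, Boston, 1993), Chaps. 1, 3 and 7.

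[14] H. Kesten, J. Math. Phys. **4**, 960 (1963).

[15] H. Duminil-Copin, S. Ganguly, A. Hammond, and I. Manolescu, Ann. Probab. **48**, 1644 (2020).

[16] P. Pincus, Macromolecules **9**, 386 (1976).

[17] H. Duminil-Copin and A. Hammond, Commun. Math. Phys. **324**, 401 (2013).

[18] Z. Lu, *Counting and displacement of square-lattice self-avoiding walks*, arXiv:2612.12470, Theorem A.

[19] T. Hara and G. Slade, Commun. Math. Phys. **147**, 101 (1992).
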